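\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\Scal}{\operatorname{Scal}}

\title{Stable naked singularities for self-gravitating wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Einstein equations in $3+1$ dimensions, weakly coupled to a
wave map with values in $\Sp^3$. We show that an open set of smooth initial
data, subject to no symmetry assumption, leads to a curvature singularity.
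Near the singularity the solution is close, at every scale, to the explicit
self-similar wave map on Minkowski space. For corotational, asymptotically
flat data we prove that this singularity is naked. Thus weak cosmic censorship
fails for this model on an open set of smooth, spherically symmetric data.
The proof combines estimates in similarity variables at two consecutive
levels of regularity.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the visibility of singularities in general relativity.
We study the Einstein--wave map system, also known as the self-gravitating
$SU(2)$ sigma model,
\begin{equation}\label{eq:main}
\operatorname{Ric}_{\mu\nu}=\kappa\,\partial_\mu U\cdot\partial_\nu U,
\qquad
\Box_gU=-(g^{\mu\nu}\partial_\mu U\cdot\partial_\nu U)\,U .
\end{equation}
Here $(M,g)$ is a four-dimensional spacetime, $U:M\to\Sp^3\subset\R^4$, and
$\kappa>0$ is the coupling constant. The matter satisfies the dominant energy
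condition. The system is invariant under multiplication of $g$ by a positive
constant, so $\kappa$ cannot be scaled away.

For $\kappa=0$ one may take the Minkowski metric $\eta$. The wave map equation
then has the self-similar solution \cite{Sha88,TS90}
\[
U_*(t,x)=\frac{(-2tx,\;t^2-|x|^2)}{t^2+|x|^2},
\]
whose gradient blows up at the origin. It is natural to ask what gravity does
to this singularity. It might prevent it, hide it in a black hole, or leave it
visible from infinity. Weak cosmic censorship asserts that the last outcome is
not generic. Bizo\'n and Wasserman \cite{BW00,BW02} constructed self-similar
solutions of \eqref{eq:main}. Their work and the numerical study
\cite{LTHA02} suggest that, for weak coupling, an open set of regular data
produces a naked singularity. To our knowledge this has not been proved.

An initial data set consists of a Riemannian $3$-manifold $(\Sigma,\bar g)$,
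a second fundamental form $\Theta$, and data $(U_0,U_1)$ for $U$ and its
normal derivative, subject to the constraint equations. We write
$\B_a=\{x\in\R^3:|x|<a\}$ and $U_*[t]=(U_*(t,\cdot),\partial_tU_*(t,\cdot))$.
Our first result needs no symmetry.

\begin{thm}\label{thm:blowup}
There exist $k\in\mathbb N$ and $\lambda,\varepsilon_0,\kappa_0\in(0,1)$ such
that the following holds for $0<\kappa\le\kappa_0$. Suppose that a smooth
initial data set contains a coordinate ball $\B_{40}$ on which
\begin{equation}\label{eq:data}
\|\bar g-\mathrm{id}\|_{H^k}+\|\Theta\|_{H^{k-1}}
+\|(U_0,U_1)-U_*[-8]\|_{H^k\times H^{k-1}}<\varepsilon_0 .
\end{equation}
Then its maximal globally hyperbolic development $(M,g,U)$ contains a future
directed, piecewise smooth timelike curve $c$ of finite length along which
the scalar curvature satisfies
\begin{equation}\label{eq:rate}
11\kappa\,s^{-2}\le\Scal\le13\kappa\,s^{-2},
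\end{equation}
where $s$ is the remaining length of $c$. Moreover, there are embeddings $A_n$
of the set $\{-4<t<-\lambda,\ |x|<7|t|\}$ into $M$, whose images cover $c$,
and rotations $R_n\in SO(4)$ such that
\begin{equation}\label{eq:scales}
\|\lambda^{-2n}A_n^*g-\eta\|_{C^2}+\|R_nU\circ A_n-U_*\|_{C^2}\le10^{-2}
\qquad\text{for all }n\ge0 .
\end{equation}
\end{thm}

Data on $\Sigma=\R^3$ are called \emph{corotational} if $\bar g$ and $\Theta$
are rotation invariant and $(U_0,U_1)$ are the data of a map of the form
$U=(\sin\psi\,\frac{x}{|x|},\cos\psi)$ with $\psi$ radial. The development is
then spherically symmetric. We denote the area radius by $r$, the future unit
normal of $\Sigma$ by $\nu$, and define the Hawking mass $m$ by
$1-2m/r=g(\nabla r,\nabla r)$. From asymptotic flatness we only use that
$r\to\infty$ and that $m$ is bounded on $\Sigma$.

\begin{thm}\label{thm:naked}
Suppose in addition that the data in Theorem \ref{thm:blowup} are corotational
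and asymptotically flat, that \eqref{eq:data} holds in the standard
coordinates of $\R^3$, and that
\begin{equation}\label{eq:data2}
\sup_\Sigma\big(|2m/r|+|\nu(r)|\big)<\varepsilon_0 .
\end{equation}
Then the following holds in the future of $\Sigma$ in $M$.
\begin{enumerate}
\item No sphere of symmetry is trapped or marginally trapped. Every outgoing
radial null geodesic is future complete, and $r\to\infty$ along it.
\item Future null infinity is incomplete. Namely, let $C$ be the outgoing null
cone from a sufficiently large sphere in $\Sigma$, and let $\underline L$ be
an ingoing radial null vector field along $C$ which is rotation invariant and
parallel along the generators. Then the future inextendible geodesics with
initial velocity $\underline L$ have uniformly bounded affine length.
\end{enumerate}
For every $\kappa\in(0,\kappa_0]$ there are data which satisfy all these
hypotheses and agree with Schwarzschild data outside a compact set.
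\end{thm}

We add some remarks.
\begin{itemize}
\item Conditions \eqref{eq:data} and \eqref{eq:data2} are open, and
$\varepsilon_0$ does not depend on $\kappa$. Statement (2) violates the
completeness of future null infinity as formulated in \cite{Chr99b,Daf05}.
Hence weak cosmic censorship fails for \eqref{eq:main} on a nonempty open
subset of the smooth corotational data.
\item The formation of the singularity is stable without symmetry, but we
prove its visibility from infinity only in the corotational class. We also do
not prove that the rescaled solutions in \eqref{eq:scales} converge.
\item The mechanism is already present at $\kappa=0$. The theorems therefore
say nothing about the vacuum equations, or about matter models which are
globally regular on Minkowski space.
\item Apart from the standard theory of the Cauchy problem, the only external
input is the linear stability of $U_*$ on Minkowski space, due to Donninger
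and Moscatelli \cite{DM26}. It is stated below as Theorem \ref{thm:DM}.
\end{itemize}

\subsection{Outline of the proof}
The proof shares a feature with Wallauch's work \cite{Wal24} on Strichartz
estimates in similarity variables. In these variables every additional
derivative gives the free flow one more unit of exponential decay, while a
self-similar potential is of lower order. One can therefore estimate the same
evolution at two consecutive integer regularities and combine the results. In
\cite{Wal24} this is done in order to reach the critical Sobolev space. We do
not use the Strichartz estimates themselves. We use the two levels to overcome
the loss of a derivative caused by a dynamical metric.

At level $k-1$ the term $(g^{\alpha\beta}-\eta^{\alpha\beta})
\partial_\alpha\partial_\beta U$ is a small source, and the spectral theory on
Minkowski space gives decay modulo symmetries. At level $k$ we keep this term
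in the principal part and use only the decay of the free flow, with the
estimate from level $k-1$ as input.

In harmonic coordinates the components of $g-\eta$ are free waves to leading
order. In similarity variables they decay except for a constant matrix, which
we remove by a linear change of coordinates. Consequently, zooming in by a
fixed factor $\lambda$ maps a small neighbourhood of $(\eta,U_*)$ into itself,
modulo affine maps and target rotations. Iteration gives Theorem
\ref{thm:blowup}. No exact self-similar solution of \eqref{eq:main} is needed.

In the corotational case we obtain in this way a spacelike curve from the
singularity to spatial infinity on which $2m/r$ is small. The monotonicity of
$m$ then controls the entire future domain of dependence of this curve, and
Theorem \ref{thm:naked} follows.

\subsection{Related results}
Christodoulou found naked singularities for dust \cite{Chr84}, where there is
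no pressure, and for the scalar field \cite{Chr94}. The latter have limited
regularity and are unstable in the class of bounded variation \cite{Chr99a}.
See \cite{Sin24} for the role of regularity in their linear stability.
Rodnianski and Shlapentokh-Rothman \cite{RSR23} constructed naked singularity
exteriors in vacuum, again of limited regularity. Guo, Had\v zi\'c and Jang
\cite{GHJ23} obtained naked singularities from smooth data for the
Einstein--Euler system. These last two works are existence results and do not
produce open sets of data. The closest works on \eqref{eq:main} are
\cite{BW00,BW02,LTHA02}.

On Minkowski space, the corotational stability of $U_*$ was proved in
\cite{Don11,CDX16}, and at optimal regularity in \cite{DW23}. Without
symmetry, mode stability is due to Weissenbacher, Koch and Donninger
\cite{WKD25}, and nonlinear stability to Donninger and Moscatelli \cite{DM26}.
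The use of many derivatives to dominate first order terms, as in Lemma
\ref{lem:damping}, appears in \cite{MRRS22,DM26}. The monotonicity arguments
in Section \ref{sec:ext} follow the approach to spherical symmetry of
Christodoulou and Dafermos, see \cite{Daf05}.

\section{Similarity variables and linear theory}

We write $z=(t,x)$, and $\partial^\beta$ denotes spacetime derivatives. We
describe $U$ by its stereographic projection $\phi=(U^1,U^2,U^3)/(1+U^4)$. For
$t<0$ the map $U_*$ corresponds to $\phi_*=x/|t|$. In harmonic coordinates,
\eqref{eq:main} becomes the reduced system
\begin{equation}\label{eq:reduced}
\begin{split}
g^{\alpha\beta}\partial_\alpha\partial_\beta g_{\mu\nu}
&=Q_{\mu\nu}(g,\partial g)-2\kappa\,\partial_\mu U\cdot\partial_\nu U,\\
g^{\alpha\beta}\partial_\alpha\partial_\beta\phi
&=-g^{\alpha\beta}\,\Gamma(\phi)(\partial_\alpha\phi,\partial_\beta\phi),
\end{split}
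\end{equation}
where $Q$ is smooth and quadratic in $\partial g$, and $\Gamma$ contains the
Christoffel symbols of $\Sp^3$. We use the following standard facts
\cite{Rin09,CBG69}. System \eqref{eq:reduced} is locally well-posed in
$H^k\times H^{k-1}$ for $k\ge5$. Solutions are unique in domains of dependence,
and smoothness persists. If the data satisfy the constraints and the harmonic
gauge condition, the solution solves \eqref{eq:main} and the coordinates are
harmonic. Every globally hyperbolic development of an open part of the data
embeds into the maximal one.

If $(g,U)$ solves \eqref{eq:main} in harmonic coordinates, then so does
$(bA^*g,RU\circ A)$ for every $b>0$, every invertible affine map $A$, and
every $R\in SO(4)$.

The similarity variables are $\tau=-\log|t|$ and $\xi=x/|t|$ for $t<0$. For
$a\ge1$ we define the scale invariant norms
\[
\|w\|_{j,a}(t)=\sum_{|\beta|\le j}|t|^{|\beta|-\frac32}
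\|\partial^\beta w(t,\cdot)\|_{L^2(\B_{a|t|})},
\qquad \|w\|_j=\|w\|_{j,12}.
\]
Linearising the second equation in \eqref{eq:reduced} at $\phi_*$, with
$g=\eta$, gives
\begin{equation}\label{eq:lin}
\eta^{\alpha\beta}\partial_\alpha\partial_\beta w+\V w=0,
\qquad \V w=B^\alpha\partial_\alpha w+Dw .
\end{equation}
The matrices $B^\alpha$ and $D$ are smooth on $\{t<0\}$ and homogeneous of
degree $-1$ and $-2$, respectively. For solutions of \eqref{eq:lin},
$\|w\|_{j,a}$ is equivalent to the $H^j\times H^{j-1}(\B_a)$ norm of
$(w,|t|\partial_tw)$ as a function of $\xi$.

Let $\mathcal G$ be the product of the Poincar\'e group and $SO(4)$, acting by
$(\Pi,R)U=RU\circ\Pi^{-1}$, and let $\mathfrak g$ be its Lie algebra. For
$X\in\mathfrak g$ the function
$X\phi_*=\frac{d}{ds}\exp(sX)\phi_*|_{s=0}$ solves \eqref{eq:lin} on
$\{t<0\}$.

\begin{thm}[{Donninger--Moscatelli \cite[Section 2]{DM26}}]\label{thm:DM}
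There is $k_0$ such that for every $j\ge k_0$ there exist $\omega\in(0,1)$ and
$C>0$ with the following property. For every smooth solution $w$ of
\eqref{eq:lin} on $\{-1\le t<0,\ |x|\le|t|\}$ there is $X\in\mathfrak g$ with
\[
|X|\le C\|w\|_{j,1}(-1),\qquad
\|w-X\phi_*\|_{j,1}(t)\le C|t|^\omega\|w\|_{j,1}(-1).
\]
\end{thm}

This is the statement that the linearised semigroup decays exponentially on
the kernel of the Riesz projection for the eigenvalues $0$ and $1$, and that
the range of this projection is spanned by the symmetry modes. If $w$ is
corotational, we may average $X$ over simultaneous rotations of $x$ and
$\phi$. The invariant elements of $\mathfrak g$ generate time translations, so
in this case $X$ can be taken to be a time translation.

The next lemma is the estimate at the top level. It allows for a perturbed
metric.

\begin{lem}\label{lem:damping}
There is $k_1\ge5$ such that for every $j\ge k_1$ there exist $c_j,C_j>0$ with
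the following property. Let $\sigma\in\{0,1\}$ and let $w$ be a smooth
solution of
\[
G^{\alpha\beta}\partial_\alpha\partial_\beta w+\sigma\V w=F
\quad\text{on }\{-1\le t\le t_1,\ |x|\le a|t|\},\qquad t_1<0 .
\]
Assume that either $G=\eta$ and $1\le a\le12$, or $a=12$ and
$\|G-\eta\|_j\le c_j$. Set
\[
e(t)^2=|t|^{2j-3}\sum_{|\beta|=j-1}\int_{\B_{a|t|}}
\big(-G^{00}|\partial_t\partial^\beta w|^2
+G^{il}\partial_i\partial^\beta w\cdot\partial_l\partial^\beta w\big)\,dx .
\]
Then $e+\|w\|_{j-1,a}\simeq\|w\|_{j,a}$ and
\[
\partial_\tau e\le-2e+C_j\big(\|w\|_{j-1,a}+t^2\|F\|_{j-1,a}\big).
\]
\end{lem}

\begin{proof}
The equivalence is clear. For $|\beta|=j-1$ the function $f=\partial^\beta w$
satisfies
\[
G^{\mu\nu}\partial_\mu\partial_\nu f+\sigma B^\mu\partial_\mu f=F_\beta .
\]
The Leibniz rule and the embedding $H^2\subset L^\infty$ give
\[
\|F_\beta\|_{L^2(\B_{a|t|})}\le C_j|t|^{\frac12-j}
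\big(\|G-\eta\|_j\|w\|_{j,a}+\|w\|_{j-1,a}+t^2\|F\|_{j-1,a}\big).
\]
Multiply the equation by $\partial_tf$, integrate over $\B_{a|t|}$, and sum
over $\beta$. The boundary $|x|=a|t|$ is spacelike or null, so its
contribution has a favourable sign. We have $|B|\lesssim|t|^{-1}$ and
$|\partial G|\lesssim|t|^{-1}\|G-\eta\|_j$. Since
$\partial_\tau=|t|\partial_t$, we obtain
\[
\partial_\tau e\le\big(\tfrac32-j+C_0+C_j\|G-\eta\|_j\big)e
+C_j\big(\|w\|_{j-1,a}+t^2\|F\|_{j-1,a}\big).
\]
The constant $C_0$ comes from the term $B^\mu\partial_\mu f$ alone and does
not depend on $j$. It suffices to take $k_1\ge C_0+5$ and $c_j$ small.
\end{proof}

From now on we fix $k\ge\max\{k_0,k_1\}+1$, and $\omega$ is the exponent from
Theorem \ref{thm:DM} for $j=k-1$. We need this theorem on a cone which is
wider than the light cone.

\begin{lem}\label{lem:wide}
Let $w$ be a smooth solution of \eqref{eq:lin} on
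$\{-1\le t<0,\ |x|\le12|t|\}$, and let $X$ be as in Theorem \ref{thm:DM} with
$j=k-1$. Then
\[
\|w-X\phi_*\|_{k-1}(t)\lesssim|t|^\omega\|w\|_{k-1}(-1).
\]
\end{lem}

\begin{proof}
Put $j=k-1$ and $\tilde w=w-X\phi_*$, and normalise $\|w\|_j(-1)=1$. For
$1<a\le2$ the trace inequality on spheres gives
$\|f\|_{L^2(\B_a\setminus\B_1)}\lesssim(a-1)^{1/2}\|f\|_{H^1(\B_a)}$. Hence
\[
\|\tilde w\|_{j-1,a}\le\|\tilde w\|_{j-1,1}
+C(a-1)^{1/2}\big(e+\|\tilde w\|_{j-1,a}\big),
\]
where $e$ is the energy of $\tilde w$ from Lemma \ref{lem:damping} with
$G=\eta$. Fix $a$ sufficiently close to $1$. Then that lemma and Theorem
\ref{thm:DM} yield $\partial_\tau e\le-e+C|t|^\omega$. Thus
$\|\tilde w\|_{j,a}(t)\lesssim|t|^\omega$.

Let $N=11/(a-1)$ and $|t|\le1/N$. The ball $\B_{12|t|}$ at time $t$ lies in
the domain of dependence of the ball $\B_{aN|t|}$ at time $Nt$. The energy
estimate between these times gives
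$\|\tilde w\|_j(t)\lesssim\|\tilde w\|_{j,a}(Nt)$, and by scaling its constant
does not depend on $t$. For $|t|\ge1/N$ the claim follows from the energy
estimate starting at time $-1$.
\end{proof}

\section{The renormalisation step}

For $t_0\in[-8,-4]$ and small $\lambda>0$ we set
\[
\W(t_0)=\big\{t_0\le t\le-\lambda,\ |x|\le\min\{23+2|t|,\,12|t|\}\big\}.
\]
This set is convex, and its base $\{t=t_0\}$ lies in $\overline{\B}_{39}$. For
metrics uniformly close to $\eta$, all other faces are spacelike and belong to
the future boundary. So a past directed causal curve can leave $\W(t_0)$ only
through the base. For $t\ge-1$ the slices of $\W(t_0)$ are the balls
$|x|\le12|t|$.

\begin{defi}
Smooth Cauchy data for \eqref{eq:reduced} on $\{t_0\}\times\overline{\B}_{39}$
are \emph{$\delta$-admissible} if they satisfy the constraints and the
harmonic gauge condition, and
\[
\sum_{|\beta|\le k}\|\partial^\beta(g-\eta)(t_0)\|_{L^2(\B_{39})}\le\delta^2,
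\qquad
\sum_{|\beta|\le k}\|\partial^\beta(\phi-\phi_*)(t_0)\|_{L^2(\B_{39})}\le\delta .
\]
Higher time derivatives are computed from \eqref{eq:reduced}.
\end{defi}

\begin{prop}\label{prop:step}
There exist $\lambda\in(0,10^{-3})$ and $\delta_0,C_*>0$ such that the
following holds for $0<\delta\le\delta_0$ and $0<\kappa\le\delta^3$. Any
$\delta$-admissible data at a time $t_0\in[-8,-4]$ develop into a smooth
solution on $\W(t_0)$ with
\begin{equation}\label{eq:C2}
\|g-\eta\|_{C^2}\le C_*\delta^2,\qquad\|\phi-\phi_*\|_{C^2}\le C_*\delta .
\end{equation}
Moreover, there are an affine map $A$, a rotation $R\in SO(4)$ and a time
$t_1\in[-8,-4]$ such that
\begin{equation}\label{eq:A}
|A(z)-\lambda z|\le C_*\delta(1+|z|),\qquad|R-I|\le C_*\delta,
\end{equation}
and $(\lambda^{-2}A^*g,\,R^{-1}U\circ A)$ has $\delta$-admissible data at time
$t_1$. For corotational data one may take $R=I$ and $A(t,x)=(a_0+a_1t,a_2x)$.
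\end{prop}

\begin{proof}
Constants $C$ do not depend on $\lambda$, while constants $C_\lambda$ may.
Neither depends on $\delta$, $\kappa$ or $t_0$. We always assume that $\delta$
is small in terms of $\lambda$. Write $h=g-\eta$.

\emph{Step 1: Existence.} On $\W(t_0)$ the function $\phi_*$ is smooth and
bounded by $12$. The source in the equation for $h$ is
$O(|\partial h|^2+\kappa)$. The source in the equation for $\phi-\phi_*$ is a
smooth function of $h$, $\phi-\phi_*$ and $\partial(\phi-\phi_*)$ which
vanishes when these do. The usual energy estimates and a continuity argument
thus give a solution on $\W(t_0)$ with
\begin{equation}\label{eq:crude}
\sum_{|\beta|\le k}\|\partial^\beta h(t)\|_{L^2}\le C_\lambda\delta^2,
\qquad
\sum_{|\beta|\le k}\|\partial^\beta(\phi-\phi_*)(t)\|_{L^2}\le C_\lambda\delta
\end{equation}
on each slice. For $t\le-1$ these bounds hold with $C$ in place of
$C_\lambda$. Sobolev embedding gives \eqref{eq:C2}. In the next two steps,
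$t\in[-1,-\lambda]$.

\emph{Step 2: The wave map.} Let $w_0$ solve \eqref{eq:lin} with the Cauchy
data of $\phi-\phi_*$ at $t=-1$. Let $X$ be the element of $\mathfrak g$
associated with $w_0$ in Lemma \ref{lem:wide}, so that $|X|\le C\delta$. Put
$\gamma=\exp X$ and $\phi_\gamma=\gamma\phi_*$. This is an exact wave map on
Minkowski space, and
\[
\|\phi_\gamma-\phi_*-X\phi_*\|_{k+2}\le C_\lambda\delta^2 .
\]
Let $w=\phi-\phi_\gamma$. Subtracting the equations for $\phi$ and
$\phi_\gamma$, we find
\begin{equation}\label{eq:w}
g^{\alpha\beta}\partial_\alpha\partial_\beta w+\V w=F .
\end{equation}
Here $F$ contains no second derivatives of $w$ and no derivatives of $h$. Each
of its terms either contains a factor $h$ or is at least quadratic in $w$,
$\phi_\gamma-\phi_*$ and their first derivatives. By \eqref{eq:crude} and the
algebra property of $H^{k-1}$, we have $\|F\|_{k-1}\le C_\lambda\delta^2$.

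We first work at level $k-1$. By \eqref{eq:crude},
\[
\|(g^{\alpha\beta}-\eta^{\alpha\beta})\partial_\alpha\partial_\beta w\|_{k-2}
\le C_\lambda\delta^3 .
\]
Hence $w-(w_0-X\phi_*)$ solves \eqref{eq:lin} up to a source of size
$C_\lambda\delta^2$ in $\|\cdot\|_{k-2}$, and its Cauchy data at $t=-1$ are of
size $C\delta^2$. The energy estimate and Lemma \ref{lem:wide} give
\[
\|w\|_{k-1}(t)\le C|t|^\omega\delta+C_\lambda\delta^2 .
\]
Now we apply Lemma \ref{lem:damping} to \eqref{eq:w} with $j=k$ and $G=g$. We
get $\partial_\tau e\le-2e+C|t|^\omega\delta+C_\lambda\delta^2$, with
$e\le C\delta$ at $t=-1$. Therefore
\begin{equation}\label{eq:wfinal}
\|\phi-\phi_\gamma\|_k(t)\le C|t|^\omega\delta+C_\lambda\delta^2 .
\end{equation}

\emph{Step 3: The metric.} Let $h_0$ be the free wave with the Cauchy data of
$h$ on $\{-1\}\times\B_{12}$. It is defined on
$\{-1\le t\le0,\ |x|\le11+|t|\}$. On the slices of this set its derivatives up
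to order $k$ are bounded by $C\delta^2$ in $L^2$, and
$\|h_0\|_{C^2}\le C\delta^2$. Let $H=h_0(0,0)$, a constant symmetric matrix.
Then
\[
\|h_0-H\|_k(t)\le C|t|\delta^2 .
\]
Indeed, one uses the $C^2$ bound for $|\beta|\le2$, and the $L^2$ bound
together with the weight $|t|^{|\beta|-3/2}$ for $|\beta|\ge3$.

By \eqref{eq:crude} and $\kappa\le\delta^3$, the right-hand side of the first
equation in \eqref{eq:reduced} is at most $C_\lambda\delta^3$ in
$\|\cdot\|_{k-1}$. As in Step 2, the energy estimate at level $k-1$ gives
$\|h-h_0\|_{k-1}\le C_\lambda\delta^3$. Lemma \ref{lem:damping}, applied to
$h-H$ with $j=k$, $G=g$ and $\sigma=0$, then yields
\begin{equation}\label{eq:hfinal}
\|h-H\|_k(t)\le C|t|\delta^2+C_\lambda\delta^3 .
\end{equation}

\emph{Step 4: Rescaling.} Write $\gamma=(\Pi,R)$ with
$\Pi(z)=\zeta+\Lambda z$, where $\Lambda$ is a Lorentz matrix. Then
$|\zeta|+|\Lambda-I|+|R-I|\le C\delta$. Choose a matrix $L$ with
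\[
L^T(\eta+\Lambda^TH\Lambda)L=\eta,\qquad|L-I|\le C\delta^2,
\]
and set $A(z)=\zeta+\lambda\Lambda Lz$. Then \eqref{eq:A} holds. The map $A$
sends $\mathcal D=[-8,-4]\times\overline{\B}_{39}$ into
$\{-9\lambda\le t\le-3\lambda,\ |x|<12|t|\}$. Let
$\tilde g=\lambda^{-2}A^*g$ and $\tilde U=R^{-1}U\circ A$. By the choice of
$L$ and the homogeneity of $U_*$,
\[
\tilde g-\eta=(\Lambda L)^T\big((h-H)\circ A\big)\Lambda L,
\qquad R^{-1}(\gamma U_*)\circ A=U_*\circ L .
\]
The last map differs from $U_*$ by $O(\delta^2)$ in $C^k(\mathcal D)$. So
\eqref{eq:wfinal} and \eqref{eq:hfinal} imply
\[
\delta^{-2}\|\tilde g-\eta\|_{H^k(\mathcal D)}
+\delta^{-1}\|\tilde\phi-\phi_*\|_{H^k(\mathcal D)}
\le C\lambda^\omega+C_\lambda\delta .
\]
We now fix $\lambda$, and then $\delta_0$, so that the right-hand side is
smaller than a suitable absolute constant. By Fubini's theorem there is
$t_1\in[-8,-4]$ at which both bounds in the definition of admissibility hold.
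The constraints and the gauge condition hold because $(\tilde g,\tilde U)$
solves \eqref{eq:main} in harmonic coordinates.

For corotational data the solution is corotational by uniqueness. Then $X$ is
a time translation and $H=\operatorname{diag}(H_{00},H_{11}I)$, so $L$ can be
chosen of the same diagonal form.
\end{proof}

\section{Stable singularity formation}\label{sec:blowup}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
Let $\delta\le\delta_0$ be small. Its smallness will be used finitely many
more times, always in terms of $\lambda$ and $C_*$. Set $\kappa_0=\delta^3$
and $\varepsilon_0=c_0\delta^2$ with a small constant $c_0$. Place the ball
$\B_{40}$ at $t=-8$ and prescribe
\[
g_{00}=-1,\quad g_{0i}=0,\quad g_{ij}=\bar g_{ij},\quad
\partial_tg_{ij}=2\Theta_{ij},\quad(U,\partial_tU)=(U_0,U_1).
\]
The harmonic gauge condition determines $\partial_tg_{0\mu}$. By
\eqref{eq:data} and \eqref{eq:reduced}, these data are $\delta$-admissible at
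$t_0=-8$.

We apply Proposition \ref{prop:step} repeatedly. This gives solutions
$(g_n,U_n)$ on $\W(t_n)$ which satisfy \eqref{eq:C2}, together with affine
maps $A^{(n)}$ and rotations $R^{(n)}$. Put
\[
A_0=\mathrm{id},\quad A_{n+1}=A_n\circ A^{(n)},\qquad
R_0=I,\quad R_{n+1}=(R^{(n)})^{-1}R_n,
\]
and $W_n=A_n(\W(t_n))$. We refer to $A_n^{-1}$ as \emph{chart $n$}. On $W_n$
we define $(g,U)$ by $A_n^*g=\lambda^{2n}g_n$ and $R_nU\circ A_n=U_n$.

These definitions are consistent. By \eqref{eq:A} and induction, in chart $n$
all $W_l$ with $l>n$ lie within distance $50\lambda$ of the origin. Hence
$W_l$ is disjoint from $W_{n-1}$ for $l>n$. The intersection $W_n\cap W_{n+1}$
is convex and contains the base of $W_{n+1}$. Its other faces are spacelike
future boundaries for both metrics. The two solutions have the same data on
the base, so they agree on the intersection.

We obtain a smooth solution on $\Rg=\bigcup_nW_n$. A past inextendible causal
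curve from a point of $W_n$ stays in $W_n$ until it reaches the base, which
lies in $W_{n-1}$. After finitely many steps it reaches $\Sigma$. Thus the
interior of $\Rg$, together with its base, is a future globally hyperbolic
development of a part of the data. We regard it as a subset of $M$. Estimate
\eqref{eq:scales} follows from \eqref{eq:C2}.

Let $c$ be the polygon through the points $z_n=A_n(-2,0)$. In chart $n$ its
$n$-th edge joins $(-2,0)$ to a point within $O(\delta)$ of $(-2\lambda,0)$.
It is therefore timelike and has length $\lambda^n(2-2\lambda)(1+O(\delta))$.
At the point of this edge with time coordinate $t$, the remaining length is
$s=\lambda^n|t|(1+O(\delta))$. Since
$\eta^{\mu\nu}\partial_\mu U_*\cdot\partial_\nu U_*=12t^{-2}$ at $x=0$, the
trace of \eqref{eq:main} and \eqref{eq:C2} give
\[
\Scal=\kappa\lambda^{-2n}\big(12t^{-2}+O(\delta)\big).
\]
This proves \eqref{eq:rate}.
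\end{proof}

We record that no point of $M$ can see the singularity.

\begin{lem}\label{lem:past}
For every $p\in M$, the causal past $J^-(p)$ meets only finitely many $W_l$.
\end{lem}

\begin{proof}
In chart $n$, every point of the base of $W_{n+1}$ is joined to $z_n=(-2,0)$
by a timelike segment in the convex set $W_n$. Every point of $W_l$ with $l>n$
lies in the causal future of this base, hence in that of $z_n$. If $J^-(p)$
met infinitely many $W_l$, the set $J^-(p)\cap J^+(z_0)$ would contain all
$z_n$. This set is compact by global hyperbolicity, which contradicts
$\Scal(z_n)\to\infty$.
\end{proof}

\section{The exterior region}\label{sec:ext}

We now assume the hypotheses of Theorem \ref{thm:naked}. Away from the axis we
write $g=-\Omega^2du\,dv+r^2g_{\Sp^2}$, where $\partial_v$ is outgoing and
$\partial_u$ is ingoing. Put $\mu=2m/r$, so that
$\Omega^2(1-\mu)=-4r_ur_v$. System \eqref{eq:main} is equivalent to the wave
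equations
\begin{align}
r_{uv}&=-\frac{\Omega^2}{4r}(\mu-\kappa\sin^2\psi)
=\frac{r_ur_v}{r}\,\frac{\mu-\kappa\sin^2\psi}{1-\mu},\label{eq:r}\\
\psi_{uv}&=-\frac{r_u\psi_v+r_v\psi_u}{r}-\frac{\Omega^2}{4r^2}\sin2\psi,
\label{eq:psi}\\
(\log\Omega^2)_{uv}&=-\frac{2r_{uv}}{r}-\kappa\psi_u\psi_v,\label{eq:Om}
\end{align}
together with the Raychaudhuri equations
\begin{equation}\label{eq:Ray}
\partial_u(\Omega^{-2}r_u)=-\tfrac\kappa2r\Omega^{-2}\psi_u^2,\qquad
\partial_v(\Omega^{-2}r_v)=-\tfrac\kappa2r\Omega^{-2}\psi_v^2 .
\end{equation}
The latter are propagated by \eqref{eq:r}--\eqref{eq:Om}. It follows that
\begin{equation}\label{eq:m}
2m_u=\kappa r_u\sin^2\psi-2\kappa r^2\Omega^{-2}r_v\psi_u^2,\qquad
2m_v=\kappa r_v\sin^2\psi-2\kappa r^2\Omega^{-2}r_u\psi_v^2 .
\end{equation}
In particular, $m_u\le0\le m_v$ wherever $r_u<0<r_v$.

\subsection{A spacelike curve from the singularity}
All charts in Section \ref{sec:blowup} are now corotational. In chart $n$ we
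have $r=\lambda^nb|x|$, where $b^2$ is the value of $g_n$ on a Euclidean unit
vector tangent to the spheres. By \eqref{eq:C2},
\[
dr=\lambda^n\big(d|x|+O(\delta^2)\big)\quad\text{on }W_n .
\]
Hence $r_u<0<r_v$ and $\mu=O(\delta^2)$ throughout $\Rg$, uniformly in $n$.

For a radial spacelike vector $T$ pointing outwards, let $T_v$ be its
component along $\partial_v$, and set $q(T)=T_v(r)/T(r)$. In Minkowski space
the vector with $(t,|x|)$-components $(-1,4)$ has $q=3/8$. If $T$ is the unit
radial vector tangent to $\Sigma$, then $T(r)^2=1-\mu+\nu(r)^2$ and
$q(T)=\frac12(1+\nu(r)/T(r))$. This is close to $1/2$ by \eqref{eq:data2}.

In the quotient by rotations, consider the polygon whose $n$-th vertex has
coordinates $(t,|x|)=(-2,8)$ in chart $n$. Continue it in chart $0$ from
$(-2,8)$ to the point $(-8,32)$ of $\Sigma$, and from there along $\Sigma$ to
infinity. By \eqref{eq:A}, the $n$-th edge lies in $W_n$ and, oriented
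outwards, is almost parallel to $(-1,4)$ in chart $n$. Rounding the corners
gives a smooth spacelike curve $\Gamma$ along which $r$ increases from $0$ to
$\infty$ and $\frac13\le q\le\frac23$.

We normalise the null coordinates by $v=r$ and $u=-r$ on $\Gamma$. Then
$r_v=q$ and $r_u=q-1$ there. With $\varepsilon=C\delta^2\ge\kappa$ we thus
have
\begin{equation}\label{eq:Gamma}
\tfrac13\le r_v\le\tfrac23,\qquad r_u<0,\qquad|\mu|\le\varepsilon
\qquad\text{on }\Gamma=\{u+v=0,\ v>0\}.
\end{equation}
The future domain of dependence of $\Gamma$ in the $(u,v)$-plane is
$\E=\{u<0,\ u+v\ge0\}$.

\begin{lem}\label{lem:ext}
The data on $\Gamma$ develop into a smooth solution on all of $\E$. It
satisfies
\[
\tfrac v4\le r\le v,\qquad\tfrac14\le r_v\le1,\qquad r_u<0,\qquad
|\mu|\le4\varepsilon,\qquad|m|\le\sup_\Gamma|m|<\infty .
\]
\end{lem}

\begin{proof}
Fix a compact triangle $\Delta=\{u\le u_1,\ v\le v_1,\ u+v\ge0\}$ with
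$u_1<0$. We argue by continuity in $u+v$. Suppose that the solution exists on
$\Delta\cap\{u+v<T\}$ and satisfies $r\ge v/8$ and $r_v>0$ there. Then $r_u<0$
by \eqref{eq:Ray}, so $r\le v$. By \eqref{eq:m} and \eqref{eq:Gamma},
\[
-\varepsilon|u|\le2m(u,-u)\le2m(u,v)\le2m(-v,v)\le\varepsilon v .
\]
Thus $|\mu|\le\varepsilon v/r\le8\varepsilon$, and \eqref{eq:r} gives
\begin{equation}\label{eq:logs}
|\partial_u\log r_v|\le10\varepsilon|\partial_u\log r|,\qquad
\big|\partial_v\log|r_u|\big|\le10\varepsilon\,\partial_v\log r .
\end{equation}
Along the segment from $(-v,v)$ to $(u,v)$ the radius decreases by a factor of
at most $8$. So $r_v$ changes by a factor of at most $8^{10\varepsilon}$, and
$\frac14\le r_v\le1$. Integration in $v$ from $\Gamma$ gives
\[
r(u,v)\ge|u|+\tfrac14(v-|u|)\ge\tfrac v4 .
\]
This improves both assumptions and yields the stated bounds.

It remains to see that the solution can be continued. On $\Delta$ we have
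$|u_1|/4\le r\le v_1$. The second inequality in \eqref{eq:logs} therefore
bounds $|r_u|$ from above and below, independently of $T$. The same is then
true of $\Omega^2$. Equation \eqref{eq:psi} is now a linear system for
$(\psi_u,\psi_v)$ with bounded coefficients and a bounded source. Gronwall's
inequality in $u+v$ bounds $\psi_u$ and $\psi_v$, and \eqref{eq:Om} then bounds
the first derivatives of $\log\Omega$. Thus $(r,\psi,\log\Omega)$ is bounded
in $C^1$, with $r$ bounded away from zero. Since
\eqref{eq:r}--\eqref{eq:Om} is a semilinear system of wave equations in one
space dimension, the solution extends smoothly beyond $u+v=T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:naked}}
Let $M^+$ be the union of $\E\times\Sp^2$ with the part of $\Rg$ which lies in
the causal past of $\Gamma$. By uniqueness the two solutions join smoothly
along $\Gamma$. A past inextendible causal curve from $\E\times\Sp^2$ meets
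$\Gamma$, and then reaches $\Sigma$. So $M^+$ is a future development of
$\Sigma$, and we regard it as a subset of $M$.

We claim that $M^+$ is the whole future of $\Sigma$. Otherwise there is a
timelike curve from $\Sigma$ which lies in $M^+$ except for its endpoint
$p\in M\setminus M^+$. It leaves every compact subset of $M^+$. If it stays in
the past of $\Gamma$, it meets infinitely many $W_l$, contrary to Lemma
\ref{lem:past}. So it enters $\E$. There $v\le4r$ stays bounded, because $r$
is continuous at $p$, and hence $u\to0$ along the curve. But then $J^-(p)$
contains points over $(-s,s)\in\Gamma$ for all small $s>0$. This again
contradicts Lemma \ref{lem:past}, and the claim follows.

We have shown that $r_v>0$ everywhere, so no sphere of symmetry is trapped or
marginally trapped. An outgoing radial null geodesic in the past of $\Gamma$
meets only finitely many $W_l$, since $r$ increases along it while
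$r\lesssim\lambda^l$ on $W_l$. Therefore it crosses $\Gamma$. In $\E$ it is a
line $u=\mathrm{const}$, and $r\ge v/4\to\infty$ along it.

Next, fix any $v_1$ so large that $(-v_1,v_1)$ lies on the part of $\Gamma$
contained in $\Sigma$. Let $-v_1\le u<0$ and $v\ge v_1$. By \eqref{eq:m} we
have $\kappa r_v\sin^2\psi\le2m_v$. So \eqref{eq:r} gives
\[
\big|\partial_v\log|r_u|\big|\le\frac{4|m|r_v}{r^2}+\frac{4m_v}{r}.
\]
Since $r\ge v_1/4$, and $m$ is bounded and increasing in $v$, the integral of
the right-hand side over $[v_1,\infty)$ is bounded uniformly in $u$. Together
with Lemma \ref{lem:ext} this shows that
\begin{equation}\label{eq:Omega}
\Omega^2(u,v)\simeq|r_u(u,v)|\simeq|r_u(u,v_1)|,
\qquad-v_1\le u<0,\quad v\ge v_1,
\end{equation}
with constants independent of $u$ and $v$. An affine parameter on the line
$u=\mathrm{const}$ is $\int\Omega^2dv$. It diverges by \eqref{eq:Omega}, which
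completes the proof of (1).

For (2), let $C=\{u=-v_1,\ v\ge v_1\}$. The field $\partial_u$ is parallel
along $\partial_v$, so $\underline L$ is a constant multiple of $\partial_u$.
The geodesic with initial velocity $\partial_u$ at $(-v_1,v)$ runs along
$v=\mathrm{const}$. It is future inextendible in $M$ as $u\to0$, because $M^+$
is the whole future of $\Sigma$. By \eqref{eq:Omega} its affine length is
\[
\int_{-v_1}^0\frac{\Omega^2(u,v)}{\Omega^2(-v_1,v)}\,du
\lesssim\int_{-v_1}^0|r_u(u,v_1)|\,du\le r(-v_1,v_1)=v_1,
\]
uniformly in $v\ge v_1$. This proves (2). The existence of data is shown in
Appendix \ref{app:data}.\qed

\appendix
\section{Initial data}\label{app:data}

Let $\chi$ be a smooth even function with $\chi=1$ on $[0,40]$ and $\chi=0$ on
$[41,\infty)$. Put $r=|x|$ and
\[
\psi_0=2\chi(r)\arctan\frac r8,\qquad\psi_1=\chi(r)\frac{2r}{64+r^2}.
\]
The corotational data $(U_0,U_1)$ with $(\psi,\nu(\psi))=(\psi_0,\psi_1)$
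agree with $U_*[-8]$ on $\B_{40}$. We look for
\[
\bar g=\Big(1-\frac{2m}r\Big)^{-1}dr^2+r^2g_{\Sp^2},\qquad
\Theta=\vartheta\Big(1-\frac{2m}r\Big)^{-1}dr^2 .
\]
With this ansatz $\nu(r)=0$, and the Hamiltonian and momentum constraints read
\[
m'=\frac\kappa4\Big(r^2\psi_1^2+(r^2-2mr)\psi_0'^2+2\sin^2\psi_0\Big),
\qquad\vartheta=\frac\kappa2\,r\psi_1\psi_0' .
\]
The first equation is linear in $m$ with smooth coefficients, and we solve it
with $m(0)=0$. The solution is odd, vanishes to third order at $0$, and is
constant for $r\ge41$. It is $O(\kappa)$ in every $C^j$ norm. The function
$\vartheta$ is even, vanishes to second order at $0$, is zero for $r\ge41$,
and is also $O(\kappa)$.

Hence $\bar g$ and $\Theta$ are smooth on $\R^3$ and agree with Schwarzschild
data for $r\ge41$. The left-hand sides of \eqref{eq:data} and \eqref{eq:data2}
are $O(\kappa)$. Since $\kappa\le\delta^3$ and $\varepsilon_0=c_0\delta^2$,
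both conditions hold if $\delta$ is small.

\begin{thebibliography}{99}

\bibitem{BW00} P.~Bizo\'n and A.~Wasserman, Self-similar spherically symmetric
wave maps coupled to gravity, \emph{Phys. Rev. D} 62 (2000), 084031.

\bibitem{BW02} P.~Bizo\'n and A.~Wasserman, On the existence of self-similar
spherically symmetric wave maps coupled to gravity, \emph{Class. Quantum
Grav.} 19 (2002), 3309--3321.

\bibitem{CBG69} Y.~Choquet-Bruhat and R.~Geroch, Global aspects of the Cauchy
problem in general relativity, \emph{Comm. Math. Phys.} 14 (1969), 329--335.

\bibitem{Chr84} D.~Christodoulou, Violation of cosmic censorship in the
gravitational collapse of a dust cloud, \emph{Comm. Math. Phys.} 93 (1984),
171--195.

\bibitem{Chr94} D.~Christodoulou, Examples of naked singularity formation in
the gravitational collapse of a scalar field, \emph{Ann. of Math.} 140 (1994),
607--653.

\bibitem{Chr99a} D.~Christodoulou, The instability of naked singularities in
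the gravitational collapse of a scalar field, \emph{Ann. of Math.} 149 (1999),
183--217.

\bibitem{Chr99b} D.~Christodoulou, On the global initial value problem and the
issue of singularities, \emph{Class. Quantum Grav.} 16 (1999), A23--A35.

\bibitem{CDX16} O.~Costin, R.~Donninger and X.~Xia, A proof for the mode
stability of a self-similar wave map, \emph{Nonlinearity} 29 (2016).

\bibitem{Daf05} M.~Dafermos, Spherically symmetric spacetimes with a trapped
surface, \emph{Class. Quantum Grav.} 22 (2005), 2221--2232.

\bibitem{Don11} R.~Donninger, On stable self-similar blowup for equivariant
wave maps, \emph{Comm. Pure Appl. Math.} 64 (2011), 1095--1147.

\bibitem{DM26} R.~Donninger and F.~Moscatelli, Blowup stability of wave maps
without symmetry, arXiv:2601.19516 (2026).

\bibitem{DW23} R.~Donninger and D.~Wallauch, Optimal blowup stability for
three-dimensional wave maps, arXiv:2212.08374.

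\bibitem{GHJ23} Y.~Guo, M.~Had\v zi\'c and J.~Jang, Naked singularities in the
Einstein--Euler system, \emph{Ann. PDE} 9 (2023).

\bibitem{LTHA02} C.~Lechner, J.~Thornburg, S.~Husa and P.~C.~Aichelburg, A new
transition between discrete and continuous self-similarity in critical
gravitational collapse, \emph{Phys. Rev. D} 65 (2002), 081501.

\bibitem{MRRS22} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, On blow
up for the energy super critical defocusing nonlinear Schr\"odinger equations,
\emph{Invent. Math.} 227 (2022), 247--413.

\bibitem{Rin09} H.~Ringstr\"om, \emph{The Cauchy Problem in General
Relativity}, European Mathematical Society, 2009.

\bibitem{RSR23} I.~Rodnianski and Y.~Shlapentokh-Rothman, Naked singularities
for the Einstein vacuum equations: the exterior solution, \emph{Ann. of Math.}
198 (2023), 231--391.

\bibitem{Sha88} J.~Shatah, Weak solutions and development of singularities of
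the $SU(2)$ $\sigma$-model, \emph{Comm. Pure Appl. Math.} 41 (1988), 459--469.

\bibitem{Sin24} J.~Singh, High regularity waves on self-similar naked
singularity interiors: decay and the role of blue-shift, arXiv:2402.00062.

\bibitem{TS90} N.~Turok and D.~Spergel, Global texture and the microwave
background, \emph{Phys. Rev. Lett.} 64 (1990), 2736--2739.

\bibitem{Wal24} D.~Wallauch, On Strichartz estimates and optimal blowup
stability of supercritical wave equations, arXiv:2411.15939 (2024).

\bibitem{WKD25} M.~Weissenbacher, H.~Koch and R.~Donninger, Mode stability of
blow-up for wave maps in the absence of symmetry, arXiv:2503.02632 (2025).

\end{thebibliography}
\end{document}
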